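\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\area}{area}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\mG}{\mathcal G}
\newcommand{\mT}{\mathcal T}

\begin{document}

\title[Strongly irreducible Heegaard splittings]{On the classification of strongly irreducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Colding, Gabai and Ketover solved the isotopy problem for irreducible Heegaard splittings of non Haken hyperbolic 3-manifolds. We solve it for strongly irreducible splittings of arbitrary closed orientable 3-manifolds, with one restriction: if the manifold is toroidal and has a non hyperbolic piece, then meridians of opposite handlebodies must meet in at least five points. In particular the irreducible splittings of every non Haken manifold can be listed without repetition.
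\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Call a Heegaard splitting \emph{wide} if every essential disc of one handlebody meets every essential disc of the other in at least five points. We prove

\begin{theorem}\label{main} There is an algorithm which decides whether two Heegaard splittings $S,S'$ of a closed orientable 3-manifold $M$ are isotopic, provided that $S$ is strongly irreducible and one of the following holds.

i) $M$ contains no incompressible torus.

ii) Every piece of the geometric decomposition of $M$ is hyperbolic.

iii) $S$ is wide, and $M$ is arbitrary.

\noindent The algorithm halts on every input and never reports an isotopy that does not exist.
\end{theorem}

\begin{corollary}\label{list} For each closed orientable $M$ one can construct a sequence of splittings in which every splitting satisfying these hypotheses appears exactly once up to isotopy. If $M$ is irreducible and non Haken, hyperbolic or not, one can construct a finite list consisting of its irreducible splittings, each appearing once.
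\end{corollary}

\begin{remarks} For hyperbolic $M$ the last sentence is the main theorem of Colding, Gabai and Ketover \cite{CGK}. Irreducible splittings of non Haken manifolds are strongly irreducible \cite{CaGo}, so Theorem \ref{main} extends their isotopy test. Earlier, Johannson \cite{Joh} treated simple Haken manifolds and Johnson \cite{Jo} treated manifolds with partially flat angled ideal triangulations. All of these manifolds are atoroidal, and part i) needs little beyond known methods.

The substance of the theorem is the toroidal case. There the splittings of a given genus are finite in number up to homeomorphism \cite{Joh}, \cite{Li}, but not always up to isotopy \cite{BDT}. Moreover genus no longer bounds the area of a minimal surface, which may spiral around a torus.
\end{remarks}

\noindent\emph{Idea of Proof.} We shrink everything outside the cores of the hyperbolic pieces and differentiate the min-max width with respect to the scale. This gives the \emph{Bounded Core Lemma}: isotopic splittings are joined by a 2-parameter sweepout whose area inside the cores is computably bounded. Differentiating a monotone min-max value is Struwe's device \cite{St}, and we use it in the form given by Marques, Neves and Song \cite{MNS}.

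Outside the cores we argue topologically, labelling the parameter square in the manner of Rubinstein and Scharlemann \cite{RS}. Between two cores a surface has one of three explicit forms. A wide surface has a unique tight position with respect to tori and vertical annuli, and this controls the Seifert pieces. As in \cite{CGK} the result is a finite graph, but now each edge records an amount of twisting along the tori. Isotopy becomes a linear problem over $\BZ$.

Section 1 sets up the labellings, \S2 treats $T^2\times I$, \S3 treats tight position and \S4 contains the Bounded Core Lemma. The algorithm is assembled in \S5. Small Seifert spaces are left to the Appendix.

\begin{remark} We have not been able to remove the word ``wide'' from iii). For Haken $M$ we also make no claim about weakly reducible splittings, which may occur in the sequence of Corollary \ref{list}.
\end{remark}

\section{Surfaces and squares of surfaces}

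Let $Y$ be a compact orientable irreducible 3-manifold. A surface $F\subset Y$ is properly embedded, has no closed component lying in a ball, and divides $Y$ into two \emph{sides} $V$ and $W$, possibly disconnected. Isotopies respect the sides. They fix $\partial Y$ unless they are called \emph{proper}.

\begin{definition} A \emph{$V$-meridian} is an essential simple closed curve of $F$ which bounds a disc in $V$, and similarly for $W$. The surface is \emph{strongly irreducible} if it has meridians of both kinds and opposite meridians always meet. It is \emph{wide} if moreover they always meet in at least five points.
\end{definition}

Splittings of genus at most one are classified in \cite{Wa}, \cite{BO}, so ours have genus $g\ge2$. If $S$ is strongly irreducible, then $M$ is irreducible, no two opposite meridians meet exactly once, and $S$ meets every incompressible torus.

Every procedure below is finite and reports only genuine isotopies. The hypotheses serve to show that it finds all of them. If a step fails on some input, that attempt is abandoned.

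\begin{definition} Let $Z$ be a disjoint union of spheres, incompressible tori and incompressible annuli, transverse to $F$. A circle of $F\cap Z$ is \emph{trivial} if it bounds a disc in $Z$. If some trivial circle is essential in $F$, then an innermost such circle is a meridian. If none is, compress $F$ along all trivial circles and discard the resulting spheres. This is \emph{cleaning} along $Z$. By irreducibility it preserves the isotopy class of $F$.

Now let $K\supset\partial Y$ be a 2-complex whose complementary regions are balls or are bounded by incompressible tori. Regions of the second kind are \emph{zones}. Suppose that $F\cap K$ is a graph; tangencies are allowed. To \emph{clean along $K$} is to clean along the frontier of a very thin neighbourhood of $K$. This deletes those components of the graph which lie in discs of $F$ and miss $\partial F$. The resulting \emph{clean} surface meets each ball in discs and each zone in a surface with essential boundary.
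\end{definition}

We shall consider families $(F_t,K_t)$ parametrized by a square, which is divided into finitely many cells. Over an open cell $\sigma$ the complex $K_\sigma$ is constant and the surface $F_\sigma$ varies by an isotopy preserving it. If $\sigma$ is a face of $\sigma'$, then $K_{\sigma'}\subset K_\sigma$, and the two cells are called \emph{incident}. Our families are generic, so each surface has at most two points of non transversality, of standard types. A \emph{chain} is a sequence of successively incident cells.

\begin{lemma}\label{chain} Suppose that some cells are labelled $V$ or $W$ and that incident cells never have opposite labels. If $W$ does not occur on the bottom of the square and $V$ does not occur on the top, then a chain of unlabelled cells joins the left side to the right side. These two sides may be single points.
\end{lemma}

\begin{proof} Otherwise, by planar duality in the barycentric subdivision, a chain of labelled cells joins bottom to top. It begins with $V$ and ends with $W$, which is impossible. \end{proof}

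\begin{definition} A cell has \emph{type $V$} if some $V$-meridian of $F_\sigma$ misses $K_\sigma$ but no $W$-meridian does. Type $W$ is defined symmetrically. The other cells are \emph{balanced}.
\end{definition}

A curve that misses $K$ continues to do so nearby, so cells of opposite types are not incident.

\begin{lemma}\label{balanced} Let the surfaces $F_t$ be incompressible or strongly irreducible.

i) If $\sigma$ is balanced, then $F_\sigma$ can be cleaned along $K_\sigma$. The result $\bar F_\sigma$ meets each zone in an incompressible or strongly irreducible surface.

ii) If $\sigma$ is a face of $\sigma'$ and both are balanced, then $\bar F_{\sigma'}$ is obtained, up to isotopy preserving $K_{\sigma'}$, by perturbing $\bar F_\sigma$ and cleaning along $K_{\sigma'}$.
\end{lemma}

\begin{proof} i) A meridian on the frontier of a thin neighbourhood of $K_\sigma$ misses $K_\sigma$, and can be made disjoint from any other curve that does. Its existence would therefore force $\sigma$ to have type $V$ or $W$. So cleaning is possible. It only exchanges discs, so the same meridians miss $K_\sigma$ afterwards. The boundary of a zone meets $V$ and $W$ incompressibly, so these are exactly the meridians of the surfaces in the zones. If there are any, then there are both kinds, and all lie in one zone because opposite meridians meet.

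ii) The discs used to clean $F_\sigma$ miss a thin neighbourhood of $K_{\sigma'}$. Hence for a nearby surface $F_{\sigma'}$ the two sets of compressions can be done in either order. Do those of $\sigma'$ first. A disc in the interior of the clean surface whose boundary misses $K_{\sigma'}$ is disjoint from $K_{\sigma'}$, and the complementary regions are irreducible. So the remaining compressions amount to an isotopy away from $K_{\sigma'}$. \end{proof}

\begin{definition}\label{push} A \emph{push} of a strongly irreducible $F$ is an isotopy $F_u$, $u\in[-1,1]$, with $F_0=F$, of the following kind. For $u<0$ the surface is pushed into $V$ while a compressing disc shrinks, so that $F_{-1}$ contains a thin tube encircled by $V$-meridians. For $u>0$ the same is done in $W$. In general position some meridian of the tube misses a given 2-complex. A push can be constructed, since Haken's algorithm finds compressing discs.

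If $\phi_s$ is an ambient isotopy from $F$ to $F'$, its \emph{square} is a generic perturbation of the family $\phi_s(F_u)$. Here the left and right sides are the single points $F$ and $F'$, and the bottom and top are the parts of the boundary where $u\le0$ and $u\ge0$.
\end{definition}

\begin{lemma}\label{solid} Isotopy is decidable for incompressible or strongly irreducible surfaces without closed components in a solid torus $Y$.
\end{lemma}

\begin{proof} Let $K$ be the union of $\partial Y$ and a meridian disc. Up to isotopy preserving $K$ there are finitely many clean surfaces with the given boundary and at most two tangencies. Join two of them if one is obtained from the other by perturbing and cleaning.

Let $F,F'$ be strongly irreducible. A push passes through a balanced cell, so we may assume that both are clean. Suppose that they are isotopic. For $u\le0$, a curve of $F_u$ that misses $K$ lies in a component of $V\setminus K$, which is simply connected. If essential it is a $V$-meridian of $F_u$ by Dehn's lemma, so it is not a $W$-meridian. The same holds for $F'$, and symmetrically for $u\ge0$. Thus Lemma \ref{chain} applies to the square of the isotopy, and by Lemma \ref{balanced} the two surfaces are connected in our finite graph. For incompressible surfaces every cell is balanced and any generic isotopy will do. \end{proof}

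\section{Surfaces in a thickened torus}

Let $T$ be a torus. The group $H_1(T;\BZ)$ acts on isotopy classes of surfaces in $T\times I$ by \emph{twists}, each of which translates the levels once around a loop. The following surfaces also arise in the work of Scharlemann \cite{Sc} and Schultens \cite{Sch}.

\begin{definition} Write $T\times I$ in some way as the product of an annulus and $S^1$. A surface of \emph{type A} is $\delta\times S^1$, where $\delta$ is a family of disjoint arcs. For \emph{type B}, add a tube along $\alpha\times\{pt\}$, where the arc $\alpha$ joins two distinct arcs of $\delta$.

For \emph{type C}, start with two parallel essential curves in $T$ and attach a band across each of the two complementary annuli. The trace of this surgery is a four-holed sphere whose lower and upper slopes meet once. Boundary parallel annuli may be added.
\end{definition}

\begin{lemma}\label{zone} Let $F\subset T\times I$ have essential boundary and no closed components.

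i) $F$ is not wide.

ii) Suppose that $F$ is incompressible or strongly irreducible, that no opposite meridians meet once, and that $F$ meets every torus isotopic to a level. Then one can construct an isotopy from $F$ to a surface of type A, B or C.

iii) Up to twists there is a finite constructible list of surfaces as in ii) with given boundary. The twists carrying one such surface to another form a computable coset, or the empty set.
\end{lemma}

\begin{proof} An incompressible $F$ consists of annuli, and under the hypotheses of ii) it has type A. Let $F$ be strongly irreducible. Consider a push $F_u$ together with the complexes $K_s=T\times\{0,s,1\}$. Lemma \ref{chain} gives a balanced chain from $s$ near $0$ to $s$ near $1$. If a balanced cell has meridians missing $K_s$, then they all lie on one side of $T\times s$, and incident cells agree about the side. At one end of the chain they lie above and at the other below. Hence in some cell no meridian misses $K_s$.

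Clean that surface. Outside a thin collar of $T\times s$ it is incompressible, so it consists of annuli. In the collar it has at most two saddles and essential boundary, and some component $P$ is not an annulus, since $F$ is compressible. One or three essential curves on two levels cannot bound modulo 2. Thus $\chi(P)=-2$, and $P$ is the trace of two bands attached to one, two or three curves. The number of curves on a level is even, so a band with both feet on one curve cuts off a disc. Since the upper curves are essential, the possibilities are as follows, up to turning $P$ over.

\begin{enumerate}
\item There are three curves, and the bands cross adjacent annuli.
\item There are two curves. One band has both feet on one curve, and the other starts between these feet, on the opposite side, and runs to the second curve.
\item There are two curves, joined by bands across different annuli.
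\item There is one curve, and the feet of the bands alternate along it.
\end{enumerate}

In (1) and (2), $P$ consists of two annuli of the same slope joined by a tube along an arc $\alpha\times\{pt\}$. The meridian of the tube meets twice the disc that remains of $\alpha\times S^1$. In (3), $P$ is the four-holed sphere of type C. Each band alone yields a meridian, and these two are opposite and meet in four points. In (4) the discs cut off by the bands meet once. This proves i).

In ii), case (4) is excluded, and spanning annuli join the collar to both ends of $T\times I$. So (3) gives type C, while (1) and (2) give $\delta\times S^1$ with a tube along $\alpha$, for some 1-manifold $\delta$. An essential loop in $\delta\cup\alpha$ would give a level torus missing $F$, and an inessential loop would give opposite meridians meeting once. So $F$ has type B.

For iii), finiteness is clear in types A and B, since there are finitely many diagrams up to Dehn twists of the annulus. In type A the surface determines $\delta$ up to homotopy, hence isotopy. In type B the four-holed sphere has only one meridian on each side, since surgery on two different discs would compress a boundary curve. So $F$ determines its two compressions, that is, $\delta$ and the result of surgery on $\delta$ along $\alpha$. In the universal cover of the annulus these show which arcs are joined by $\alpha$, and so they determine $\alpha$. In both types it remains to compare diagrams. The twist in the $S^1$ direction acts trivially, and the Dehn twist acts freely because the diagram joins the two boundary circles.

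In type C the upper slope determines the pair of bands, up to an isotopy of $T$ preserving the lower curves. So the four-holed sphere is determined up to twists by its boundary and its sides. It is preserved by the twist along its lower slope, performed near the bottom, and by the twist along its upper slope, performed near the top. These generate all twists. Hence $F$ is determined by its boundary, its sides and its boundary parallel annuli. \end{proof}

\section{Tight Position Lemma}

In this section $\partial Y$ is empty or consists of incompressible tori.

\begin{definition} A surface $F$ is \emph{good} if it is incompressible or wide, its boundary is essential, and no component is a torus or a boundary parallel annulus. Let $Z$ be a disjoint union either of incompressible tori, or of essential annuli with $\partial Z$ meeting $\partial F$ minimally.

A \emph{fold} is a complementary region of $F\cup Z$, disjoint from $\partial Y$, which is a parallelism between an annulus of $F$ and an annulus of $Z$. It is \emph{removed} by pushing $F$ across it. We call $F$ \emph{tight} if it is transverse to $Z$, every component of $F\cap Z$ is essential in $Z$, and there are no folds.
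\end{definition}

For tori the existence of such positions is well known; compare \cite{BSS}, \cite{KQ}. We need their uniqueness.

\begin{lemma}\label{tight} (\textbf{Tight Position Lemma}) One can construct an isotopy from a good surface to a tight one. If two tight good surfaces are isotopic, then they are isotopic by an isotopy preserving $Z$.
\end{lemma}

\begin{proof} Two distinct folds are either disjoint, in which case their removals commute, or they meet in one circle, in which case removing either gives the same surface up to isotopy preserving $Z$. Any other contact would give a torus component of $F$ or a compressible torus in $Z$. By induction, if $F\cap Z$ is essential in $Z$, then all ways of removing folds lead to the same \emph{tight form}.

Suppose that a disc $\Delta\subset Z$ is cut off by an arc of $F\cap Z$, or by a circle essential in $F$, and that its interior meets $F$ only in circles inessential in $F$. We then label $F$ by the side on which $\Delta$ lies near its frontier. A circle of this kind is a meridian. An arc $a$ of this kind joins adjacent curves of $\partial F$, and the frontier of a neighbourhood of $a$ and these two curves is a meridian $m(a)$ on the same side. An unlabelled surface can be cleaned along $Z$ and so has a tight form.

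Two unlabelled surfaces separated by a single tangency have the same tight form. Indeed, regard them as one surface meeting two parallel copies of $Z$, and clean along both, as in Lemma \ref{balanced} ii). A saddle between two spanning arcs would create a label, and a saddle among circles involves at least one trivial circle. So between the copies there remain only vertical annuli and rectangles and at most one fold. An incompressible good surface is never labelled, so the lemma holds for it.

Now let $F$ be wide. We claim that in a generic square the closure of a $V$ region never meets the closure of a $W$ region. If the two labels are seen on parallel copies of $Z$, then they are disjoint, and the associated meridians meet at most four times, near $\partial F$. This leaves two regions lying diagonally at a double saddle, the other two regions being unlabelled. Then the labels $a,b$ arise from the curves of an unlabelled position by surgery along a first and a second band respectively. Draw them in the trace of the two surgeries.

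If both are circles, they can be made to cross only at the feet of the second band, at most twice at each. An arc arises from a band between two spanning arcs, and may be taken to run to either end of that annulus. So if both are arcs, we run them to the same end and they become disjoint. If $b$ is an arc and $a$ a circle, they are disjoint unless the first band has both feet on a spanning arc, and then they cross at most once. In every case opposite meridians meet at most four times. This proves the claim.

In a push, $F_{-1}$ has a $V$-meridian missing $Z$, so it is not labelled $W$. Likewise $F_1$ is not labelled $V$. By the claim some $F_u$ is unlabelled, which proves existence.

For uniqueness let $F$ be tight and $u<0$, and suppose that $\Delta$ labels $F_u$ by $W$. If $\Delta$ is cut off by an arc, it contains a component of $Z\cap W$. This is impossible because that component is a spanning rectangle. If $\Delta$ is cut off by a circle, it misses $F$ and so lies in $V$. Then its boundary is a meridian of both sides of $F_u$, which is again impossible. So Lemma \ref{chain} applies to the square of an isotopy between tight surfaces, each label being extended to the closure of its region. It gives a path through unlabelled regions and the edges between them, and along this path the tight form is constant. \end{proof}

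\begin{lemma}\label{pieces} If a wide Heegaard surface $S$ is tight with respect to a family $Z$ of incompressible tori, then it meets each complementary piece in a good surface.
\end{lemma}

\begin{proof} The annuli $Z\cap V$ are incompressible in $V$, and none is boundary parallel since there are no folds. A meridian disc meeting them minimally either misses them or boundary compresses one of them to an essential disc. So some $V$-disc misses $Z$, and likewise some $W$-disc. Their boundaries lie in one component of $S\setminus Z$, and all other components are incompressible. An innermost boundary parallel annulus, since it does not bound a fold, would enclose a component other than an annulus in a solid torus. That component is compressible and lies in a collar of a torus, contrary to Lemma \ref{zone} i). \end{proof}

\begin{definition} Let $F,F'$ have the same boundary, meeting every torus of $\partial Y$. A proper isotopy from $F$ to $F'$ advances the annuli of $V\cap T$ by some number $n_T$ of places around each boundary torus $T$. The vector $n=(n_T)$ is its \emph{shift}. Let $\rho^nF$ be obtained by translating the boundary tori this far and dragging a collar along. A proper isotopy with shift $n$ exists exactly when $\rho^nF$ is isotopic to $F'$.
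\end{definition}

\begin{lemma}\label{seifert} Let $Y$ be a Seifert piece with non empty boundary, and let $F,F'\subset Y$ arise as in Lemma \ref{pieces}. The set of shifts of proper isotopies from $F$ to $F'$ can be computed, as a finite union of cosets.
\end{lemma}

\begin{proof} If $Y$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle, choose a fibration transverse to $\partial F$. In all other cases the base is hyperbolic. Cut $Y$ into solid tori by essential vertical annuli $Z$, and make $F$ and $F'$ tight. Since $Z\cup\partial Y$ is connected, either every annulus meets $F$ in spanning arcs, or $\partial F$ and $F\cap Z$ consist of fibres.

We first show that $F$ meets each solid torus $U$ in an incompressible or strongly irreducible surface. This is clear if $F$ is incompressible, so let it be wide. Take a disc on a given side meeting $Z$ minimally. If it meets $Z$, consider an outermost subdisc. If this abuts an annulus of $Z\setminus F$, it yields a meridian missing $Z$, as there are no folds. If it abuts a rectangle, slide it along the rectangle to $\partial Y$, obtaining a boundary compression along an arc $b$ that misses $Z$. So each side has a meridian which misses $Z$ or is of the form $m(b)$.

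Such a meridian meets a curve of $F\cap\partial U$ at most four times. Hence no curve of $F\cap\partial U$ is a meridian. But an essential curve of a strongly irreducible Heegaard surface that bounds a disc in $M$ is a meridian \cite[Lemma 2.2]{Sc}. So these curves either bound disc components of $F\cap U$ or are homotopically nontrivial, and meridians of $F\cap U$ are meridians of $F$. Suppose that $F\cap U$ has a $V$-meridian. The curve or arc just found on the side $W$ must meet it, and so lies in the same component of $F\cap U$. In the case of an arc, boundary compressing the adjacent annulus of $W\cap\partial U$ gives a $W$-meridian of that component. This proves the assertion.

By Lemmas \ref{tight} and \ref{solid} we can therefore test any single shift $n$. Tighten $\rho^nF$, compare its intersection with $Z$ to that of $F'$, and compare the pieces in the solid tori. It remains to reduce to finitely many $n$.

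Suppose that there are spanning arcs. Realize $\rho^n$ by translation along the fibres, so that $\rho^nF$ is tight. For an annulus with ends on $T$ and $T'$, agreement of the arcs is an equation $\pm n_T\pm n_{T'}=\mathrm{const}$. By connectedness the system has at most one solution, unless the fibres can be coherently oriented. In that case the solutions, if any, form one arithmetic progression. A full turn of the circle action is then a nonzero period of the set of shifts, so finitely many tests suffice.

Suppose that $\partial F$ consists of fibres. Pass to the cover corresponding to the fibre subgroup, and fix a lift $\tilde T$ of a boundary torus $T$. From a curve on $\tilde T$, follow the annuli of the lifted surface cut along $Z$. One arrives at a boundary component other than $\tilde T$, or at a piece which is not an annulus. Record that boundary component, or the solid torus containing that piece. The record is unchanged by removing folds and by isotopy preserving $Z$, whereas $\rho^n$ moves the initial curve $n_T$ places. As the base is hyperbolic, the stabilizer of $\tilde T$ acts freely on the possible records. So the records of $\rho^nF$ and $F'$ agree only for a finite computable set of values of $n_T$. \end{proof}

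\section{Bounded Core Lemma}

Let $M$ be closed, orientable and irreducible, with at least one hyperbolic piece. Its geometric decomposition and hyperbolic structures are computable; see \cite{Ku}. Let $X\subset M$ be a disjoint union of compact cores of the hyperbolic pieces, with horospherical boundary. If $M$ is hyperbolic, then $X=M$.

Given $S$ and $S'$ of genus $g$, construct Heegaard foliations with these as leaves, each running from a spine of $V$ to a spine of $W$. If $S$ and $S'$ are isotopic, a path of such foliations joins the two \cite[\S1]{CGK}. This is a sweepout over a square, with the given foliations on the left and right and with spines on the bottom and top. Let $\Pi$ consist of its images under smooth families of diffeomorphisms, isotopic to the identity and equal to it over the boundary of the square. The \emph{width} of $\Pi$ is the infimum over $\Pi$ of the largest area of a slice. We use the following consequence of the multi-parameter min-max theorem of \cite[\S2]{CGK}, which includes Ketover's genus bound \cite{K}.

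\begin{theorem}\label{minmax} In any metric, if the width exceeds the largest area over the boundary of the square, then it equals $\sum n_i\area(\Gamma_i)$. Here the $\Gamma_i$ are closed connected embedded minimal surfaces, the $n_i$ are positive integers, and $\sum n_i\max(0,-\chi(\Gamma_i))\le2g$.
\end{theorem}

\begin{lemma}\label{core} (\textbf{Bounded Core Lemma}) From $M$, $X$ and the two foliations one can compute $C$ such that, if $S$ and $S'$ are isotopic, some $\{S_t\}\in\Pi$ has hyperbolic area $\area(S_t\cap X)\le C$ for all $t$.
\end{lemma}

\begin{proof} Choose a smooth function $f\ge0$ with
$$f'\le-f,\qquad f''\ge f/2,$$
equal to $e^{-r}$ near $r=0$ and to zero for $r\ge r_0$. To obtain it, follow $e^{-r}$ up to $r=1$, continue by a solution of $f''=f/2$ until that vanishes, extend by zero, mollify and rescale.

Fix a metric $h_0$ on $M$ which is hyperbolic on $X$ and on disjoint outer collars $dr^2+e^{-2r}h_T$, $0\le r\le r_0+4$. For $\lambda\ge0$ define $h_\lambda$ as follows. On $X$ it is $h_0$. For $0\le r\le r_0+3$ it is
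$$dr^2+\big((1-e^{-\lambda})f(r)+e^{-\lambda-r}\big)^2h_T.$$
Beyond the collars it is $e^{-2\lambda}h_0$. For $r_0+3\le r\le r_0+4$ it is $e^{-2\lambda\beta(r)}dr^2+e^{-2\lambda-2r}h_T$, where $\beta$ increases from 0 to 1. Let $M'$ be the part of $M$ beyond the level $r_0$. These metrics have three properties.

\begin{enumerate}
\item Up to the level $r_0+3$ the curvature is at most $-1/2$.
\item Between the levels $r_0$ and $r_0+3$ the metric is hyperbolic.
\item The logarithmic $\lambda$-derivative of the area element of any tangent plane is at most $0$, and on $M'$ it is at most $-1$.
\end{enumerate}
For (3), note that $f\le e^{-r}$ and that every plane in a collar contains a direction tangent to the torus.

Let $A_0$ bound the $h_0$-areas of the leaves of the two foliations, and put $C_0=\max(A_0+1,\,5+32\pi g)$. Let $A$ be the width for $h_0$, which need not be known, and consider $0\le\lambda\le2A+3$. As in \cite[Lemma 2]{MNS}, White's structure theorem \cite{Wh} lets us perturb this path of metrics arbitrarily little so that, for almost every $\lambda$, all closed embedded minimal surfaces are nondegenerate. These surfaces lie in countably many families depending smoothly on $\lambda$. The width $w(\lambda)$ is Lipschitz. If $w(\lambda)\le C_0$ for some $\lambda$, the lemma holds with $C=2C_0$. Suppose not.

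By Theorem \ref{minmax}, $w$ agrees at almost every point with one of countably many smooth functions $\sum n_i\area(\Gamma_i(\lambda))$, and so its derivative does too. By minimality, that derivative is the integral over $\sum n_i\Gamma_i$ of the derivative of the area element. Since $w(0)\le A+1$ and $w\ge0$, we have $w'>-1/2$ on a set of positive measure. By (3), for a small enough perturbation there is a $\lambda$ with
$$w(\lambda)=\sum n_i\area(\Gamma_i),\qquad\sum n_i\area(\Gamma_i\cap M')<1.$$
By the coarea formula some level $r\in[r_0,r_0+1]$ meets the $\Gamma_i$ transversely, in curves of total weighted length less than 2.

A disc of $\Gamma_i$ bounded by one of these curves cannot reach the level $r_0+2$. For if it did, lift it to the universal cover of $M$. The tori are incompressible, so by (2) the lift would pass through the centre of an almost hyperbolic unit ball which lies over $M'$ and misses its boundary. The monotonicity formula would give it area greater than 1 there.

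Let $\Omega_i$ be the union of these discs with the part of $\Gamma_i$ inside the level $r$. Its Gauss curvature is at most $-1/4$. No component of $\Gamma_i\setminus\Omega_i$ is a disc, so the negative Euler characteristics of the components of $\Omega_i$ add up to at least $\min(0,\chi(\Gamma_i))$. A compact connected surface of curvature at most $-1/4$, area $a$ and boundary length $\ell$ satisfies $\ell^2\ge4\pi\chi a+a^2/4$ \cite[\S2.2]{BZ}, and hence $a\le2\ell+16\pi\max(0,-\chi)$. Summing gives $w(\lambda)<1+4+32\pi g\le C_0$, a contradiction. \end{proof}

Next we convert area into combinatorics. In each hyperbolic piece choose small disjoint cusp neighbourhoods and a fine generic net in a slightly enlarged complement. In the hyperboloid model these give light-like and time-like vectors, hence linear functions. Divide the piece according to which function is smallest. The cells of this Voronoi decomposition are convex. There is one for each cusp, and the others are small polyhedra.

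Let $K(a)$ be the 2-skeleton obtained when the time-like vectors are perturbed by a parameter $a$ in a small ball. Choose $X$ to contain all of these in its interior. An \emph{overlay} is a union of at most three of the $K(a)$ in general position. By convexity its complementary regions in $M$ are balls and zones, and the union of the zones is a copy of $M\setminus X$.

\begin{lemma}\label{weight} One can compute $N$ with the following property. If $S$ and $S'$ are isotopic, there is a family $(S_t,K_t)$ as in \S1 such that each $K_t$ is an overlay whose edges meet $S_t$ at most $N$ times. On the left and right sides $K_t=K(0)$ and the $S_t$ are leaves of the given foliations. These two sides are joined by a balanced chain.
\end{lemma}

\begin{proof} Take the foliations in general position with respect to $K(0)$. Take the sweepout of Lemma \ref{core}, made constant across a strip along the left side and a strip along the right. Cut off the bottom and top so close to the spines that the surfaces there have very small $V$- and $W$-meridians respectively.

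Choose $a,b$ at random. Each edge of $K(a)\cup K(b)$ lies on a line whose distribution has bounded density with respect to the invariant measure on lines. By Crofton's formula the expected number of intersections with $S_t$ is at most a computable multiple of $C$. For $K(0)\cup K(b)$ and $t$ in a strip there is a similar bound, using the planar formula and the known graphs $S_t\cap K(0)$.

So there is a computable $N_0$ such that for each $t$ the following hold with probability greater than $0.99$. The surface $S_t$ is transverse to the random edges and meets them at most $N_0$ times; and if $t$ is on the bottom or top, a small meridian misses both complexes. These conditions are open in $(t,a,b)$, so they hold with that probability throughout a neighbourhood of $t$.

Tile the rest of the square by sufficiently small closed bricks, each meeting at most six others and at most one strip. Arrange that at most three bricks or strips contain any point. Give the strips the parameter $0$ and the bricks independent random parameters. For each touching pair consider the event that the conditions fail somewhere on their union, or on their intersection if one is a strip. This event has probability less than $0.01$ and is independent of all but at most twelve of the others. By the Lov\'asz local lemma some choice avoids all of these events.

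Let $K_t$ be the union of the complexes of the bricks and strips containing $t$, and make the surfaces generic. Every edge of $K_t$ comes from one complex or from a pair, which gives $N$. No cell on the bottom has type $W$ and none on the top has type $V$, so Lemma \ref{chain} provides the chain. \end{proof}

\section{Removing the duplications}

By real algebraic geometry we can decompose the parameter spaces of overlays into finitely many cells, compatibly with forgetting a parameter, so that over each cell the overlay varies by isotopy. We identify overlays over the same cell.

For an overlay $K$, let $X_K$ be a thin neighbourhood of the union of $K$ and its complementary balls. It is a copy of $X$. A \emph{pattern} is a surface in $X_K$ with essential boundary which meets the balls in discs and the edges at most $N$ times, has at most two points of non transversality, and meets $K$ in a graph each of whose components meets an edge. Up to isotopy preserving $K$ the patterns form a finite constructible set.

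Each cleaned surface $\bar S_\sigma$ of the chain in Lemma \ref{weight} meets $X_{K_\sigma}$ in a pattern. The first of them belongs to a finite constructible set of surfaces isotopic to $S$, namely the leaves of the given foliation cleaned along $K(0)$. The last belongs to a similar set for $S'$. We run the tests below for every choice of a first and a last surface.

\vskip8pt
\noindent\emph{Proof of Theorem \ref{main} ii).} This case includes closed hyperbolic manifolds. Every zone is a thickened torus. Let $G$ be the free abelian group of twists in the zones.

Define a finite graph $\mG$ as follows. A vertex $v$ is an overlay with a closed surface $\Sigma_v$, made of a pattern and of one surface from the list of Lemma \ref{zone} iii) in each zone. An edge from $v$ to $w$ has a label $\gamma\in G$ and asserts that $\Sigma_v$ is isotopic to $\gamma\Sigma_w$. At each vertex put loops labelled by generators of the group of twists which preserve its surfaces in the zones. For each small perturbation of $\Sigma_v$ and each overlay contained in that of $v$, try to clean along the smaller overlay and to apply Lemma \ref{zone} ii) in its zones. If this succeeds with result $\gamma\Sigma_w$, add an edge labelled $\gamma$.

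Write the first and last surfaces as $\gamma\Sigma_v$ and $\gamma'\Sigma_{v'}$. Twists are homeomorphisms of $M$, so if some path from $v$ to $v'$ has total label $\gamma'-\gamma$, then $S$ and $S'$ are isotopic.

Conversely, suppose that they are isotopic, and take the chain of Lemma \ref{weight}. By Lemmas \ref{balanced} i) and \ref{zone}, each of its cleaned surfaces has the form $\gamma_i\Sigma_{v_i}$. Twists can be supported deep in the zones, so they commute with perturbing and cleaning. By Lemma \ref{balanced} ii), an edge and some loops join $v_i$ to $v_{i+1}$ with total label $\gamma_{i+1}-\gamma_i$. So the required path exists.

The labels of the paths from $v$ to $v'$, if there are any, form a coset of the subgroup generated by the cycles in that component of $\mG$. Membership in this coset is decidable. \qed

\vskip8pt
\noindent\emph{Proof of Theorem \ref{main} iii).} By i) we may assume that $M$ is toroidal. Let $\Theta$ be the closure of $M\setminus X$. Choose incompressible tori $\mT\supset\partial X$ which cut $\Theta$ into Seifert pieces with boundary, thickened tori included.

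Remove the folds of the first and last surfaces with respect to $\partial X$. Then tighten them inside $\Theta$ with respect to the other tori, using Lemmas \ref{pieces} and \ref{tight}. Call the results $S$ and $S'$ again. If $X$ is empty, simply tighten the given surfaces. By Lemma \ref{tight} they can be isotopic only if they meet $\mT$ in isotopic curves, so assume that both meet it in the same curves $c$, with the same sides. If there is an $n\in\BZ^{\mT}$ whose restriction to each piece is the shift of a proper isotopy from $S$ to $S'$ in that piece, then these isotopies fit together and $S$ is isotopic to $S'$. Lemma \ref{seifert} computes the shifts in the Seifert pieces. We now compute a sufficient set of shifts for $X$.

Seen from $X$, the removal of a fold either deletes a boundary parallel annulus or joins two adjacent boundary curves by an annulus. Each of these moves lowers the number of boundary curves. Let the vertices of a finite graph $\mG'$ be the pairs consisting of a pattern and a sequence of such moves which leaves boundary isotopic to $c\cap\partial X$. For each vertex fix an isotopy of its boundary to $c\cap\partial X$. There are two kinds of edges.

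\begin{enumerate}
\item Join two sequences for the same pattern when they differ by one of the two relations between folds in the first paragraph of the proof of Lemma \ref{tight}.
\item Suppose that perturbing a pattern $P\subset X_K$ and cleaning along $K'\subset K$ gives a pattern $P'\subset X_{K'}\subset X_K$, with only annuli in the collar between $X_{K'}$ and $X_K$. The annuli with both ends on $\partial X_K$ can be deleted from $P$, and those with both ends on $\partial X_{K'}$ can be joined to $P'$. The two results differ by a product collar. Join the vertices obtained by continuing them with the same further moves.
\end{enumerate}
Each edge is an explicit proper isotopy in $X$. Label it by its shift. The surfaces $S\cap X$ and $S'\cap X$ are vertices, and the labels of paths between them form a computable coset $\Lambda$ of genuine shifts, or the empty set.

Suppose that $S$ and $S'$ are isotopic, and that we started from the ends of the chain of Lemma \ref{weight}. By Lemma \ref{tight}, all the surfaces $\bar S_\sigma$ have the same tight form with respect to $\partial X$. Removing folds does not change the Euler characteristic in $X$, so all their patterns have the same Euler characteristic. Hence between the patterns of incident cells there are only annuli, and an edge of kind (2) joins a tight form of one to a tight form of the other. Edges of kind (1) connect any two ways of tightening one surface.

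So the chain gives a path in $\mG'$, and each of its edges is the restriction of an isotopy of the closed surface which preserves $X$. Together they give an isotopy from $S$ to $S'$ preserving $X$, with shift $n_X\in\Lambda$. In $\Theta$ the surfaces $\rho^{n_X}(S\cap\Theta)$ and $S'\cap\Theta$ are then isotopic and tight. By Lemma \ref{tight} they are isotopic preserving $\mT$, so $n_X$ extends to a vector $n$ as above.

Thus it suffices to decide whether some $n\in\BZ^{\mT}$ restricts to an element of $\Lambda$ on $\partial X$ and to a shift on every Seifert piece. This amounts to finitely many systems of linear equations over $\BZ$. \qed

\vskip8pt
\noindent\emph{Proof of Theorem \ref{main} i).} By geometrization $M$ is hyperbolic, which is covered by ii), or is Seifert fibred over $S^2$ with at most three exceptional fibres, which is covered by the Appendix. \qed

\vskip8pt
\noindent\emph{Proof of Corollary \ref{list}.} Enumerate the simplicial Heegaard splittings in the iterated barycentric subdivisions of $M$. Discard one whenever the algorithm finds it isotopic to an earlier one. The first occurrence of an isotopy class is never discarded, and under the hypotheses of Theorem \ref{main} every later one is. The second statement follows from \cite{CGK} if $M$ is hyperbolic, and from the Appendix otherwise. \qed

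\section{Appendix: Small Seifert spaces}

Lens spaces and $S^3$ have no irreducible splittings of genus at least two \cite{BO}, \cite{Wa}. So let $M$ fibre over $S^2$ with exceptional fibres of orders $p,q,r\ge2$.

By Moriah and Schultens \cite{MS}, an irreducible splitting is vertical, of genus two, or horizontal. A horizontal splitting consists of two pages of an open book whose binding is a single fibre. The binding determines the pages, since its exterior has first Betti number one, and turning the pages exchanges the two sides. Thus there are at most four horizontal splittings, all constructible.

\begin{lemma} Distinct horizontal splittings have distinct genera. \end{lemma}

\begin{proof} Suppose that the fibre of order $r$ is a binding. The page has degree $m=\operatorname{lcm}(p,q)$ over the base, and the genus is $1+m(1-1/p-1/q)$. The boundary of the page and the meridian of the binding form a basis, which the regular fibre meets $m$ and $r$ times. So $m$ and $r$ are coprime. If the fibre of order $q$ is also a binding, it follows that $p,q,r$ are pairwise coprime. The two genera are then $(p-1)(q-1)$ and $(p-1)(r-1)$, which differ. A regular binding gives the genus $1+\operatorname{lcm}(p,q,r)(2-1/p-1/q-1/r)$, which is larger than all the others. \end{proof}

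Boileau, Collins and Zieschang \cite{BCZ} classify the genus two splittings up to isotopy, with and without an ordering of the sides, explicitly in terms of the Seifert invariants. Sedgwick \cite{Se} determines, in the same terms, which horizontal splittings are irreducible. With the lemma this gives the list of irreducible splittings without repetition.

Every splitting is isotopic to a member of this list or to a stabilization of one, and such an isotopy can be found by search. To compare $S$ and $S'$, find one for each, and report an isotopy if both lead to the same member of the list without stabilization.

\end{document}
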